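\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\oo}{\mathfrak o}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stable}{Stable}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The telescope conjecture over the Steenrod algebra]{The telescope conjecture for comodules over the dual Steenrod algebra}
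\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for every prime $p$, that every smashing localization of the stable category of comodules over the mod $p$ dual Steenrod algebra is finite. Thus the telescope conjecture, which fails for spectra, holds in the category that computes the Adams $E_2$-term.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The global form of Ravenel's telescope conjecture \cite{Rav84} asserts that every smashing localization of the $p$-local stable homotopy category is a finite localization. If this were so, the thick subcategory theorem of Hopkins and Smith \cite{HS} would classify the smashing localizations too. Burklund, Hahn, Levy, and Schlank showed in \cite{BHLS} that the conjecture is false.

The same question has been studied in many algebraic settings. The answer is positive for derived categories of commutative Noetherian rings by Neeman \cite{Nee}, for finite groups by Benson, Iyengar, and Krause \cite{BIK}, and for finite group schemes by these authors and Pevtsova \cite{BIKP18}. In each case it is deduced from a classification of all localizing ideals. Keller \cite{Kel} showed that the conjecture can fail without Noetherian hypotheses, and Hrbek \cite{Hrb} related its validity for schemes to separation properties of local rings. For $BP_*BP$-comodules, Hovey \cite{Hov} and Barthel and Heard \cite{BH} compared particular chromatic localizations with their finite counterparts.

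Let $A$ be the mod $p$ dual Steenrod algebra and let $\Stable(A)$ be its stable category of comodules. At $p=2$, Palmieri proved nilpotence and periodicity theorems in this category \cite{Pal01}, and Litterell \cite{Lit} classified the thick subcategories of compact objects. Palmieri has recently proved a nilpotence theorem at odd primes \cite{Pal26}. To our knowledge, the telescope conjecture for $\Stable(A)$ has remained open at every prime. We prove it here.

\begin{thm}\label{main}
For every prime $p$, every smashing localization of $\Stable(A)$ is finite. Taking compact acyclic objects therefore gives a bijection
\[\left\{\begin{tabular}{@{}c@{}} smashing localizations \\ of $\Stable(A)$\end{tabular}\right\}\stackrel{\sim}{\longrightarrow}\left\{\begin{tabular}{@{}c@{}} thick subcategories \\ of $\Stable(A)^c$\end{tabular}\right\}.\]
\end{thm}

At $p=2$ it follows from this and \cite{Lit} that the smashing localizations correspond to the Thomason subsets of the space of invariant prime ideals in $\Ext_D^{**}(\FF_2,\FF_2)$, where $D=A/(\xi_1^2,\xi_2^4,\xi_3^8,\ldots)$.

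The Noetherian method is not available here. Polynomial rings in infinitely many variables occur as cohomology rings of quotients of $A$, and over such a ring the residue fields do not even detect the zero object. Nor is the theorem true for all connected Hopf algebras of finite type (Proposition \ref{counter}). Following Krause \cite{Kra}, we study a smashing localization through the maps of compact objects that it kills. Tensor nilpotence of the relevant maps is not enough: we need one exponent that works for all of them. We obtain it from a translation symmetry in the tail of Milnor's coproduct formula.

Section 2 fixes notation, and Section 3 collects what we need about finite-dimensional Hopf algebras. Section 4 contains the central argument, which produces the uniform exponent. In Section 5 we use it to prove the telescope conjecture for the Frobenius kernels of $\Spec A$. In Section 6 we show that each smashing localization other than the identity is detected on a single Frobenius kernel, and we deduce Theorem \ref{main}. An appendix treats the Frobenius-linear equations over valuation rings that arise in Section 5.

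\subsection{Conventions}
Fields have characteristic $p$. A \emph{group} is a unipotent affine supergroup scheme over a field, apart from $\GG_m$, $GL_n$, and semidirect products with $\GG_m$. When $p=2$ we use ordinary group schemes and omit all odd coordinates. Suspensions include shifts of internal degree or parity. Thick and localizing subcategories are closed under all suspensions, and we often omit suspensions from the notation.

\section{Preliminaries}

\subsection{Smashing localizations}
Our categories are stable symmetric monoidal $\infty$-categories, compactly generated by the suspensions of the unit $\one$. A \emph{stable morphism} is a symmetric monoidal functor that preserves colimits. Its right adjoint satisfies the projection formula. A \emph{ring} is an associative algebra object, such as $\End(X)=X\otimes X^\vee$ for compact $X$. Since $\one$ is compact, a filtered colimit of nonzero rings is nonzero.

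An \emph{idempotent triangle} is a cofiber sequence $e\to\one\to f$ with $e\otimes f=0$. The smashing localizations are the functors $f\otimes-$. Such a localization is \emph{finite} if its kernel is generated by compact objects. Every thick subcategory of compact objects is the class of compact acyclics of a unique finite localization. Stable morphisms preserve idempotent triangles and finite localizations. See \cite{HPS,BF} for these facts. We write $f_X$ for the finite localization away from a compact object $X$.

For a tuple $a=(a_1,\ldots,a_l)$ of homogeneous elements of $\pi_*\one$, let $Y/a$ be the tensor product of $Y$ with the cofibers of the $a_i$. Each $a_i^2$ acts as zero on $Y/a$. If every $a_i$ acts nilpotently on $Y$, then $Y$ lies in the thick subcategory generated by $Y/a$.

Let $e_a\to\one\to f_a$ be the finite localization away from $\one/a$. Then $Y\otimes f_a=0$ if and only if $a_i^{-1}Y=0$ for all $i$. Hence $f_a$ is unchanged if the $a_i$ are replaced by powers, and $f_a\otimes f_{a'}=f_{(a_ia'_j)}$. It also follows that
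\begin{equation}\label{swap}
Y\otimes f_a\simeq Y\otimes f_{a'}\text{ under }Y\quad\text{if }(a_i-a_i')^{-1}Y=0\text{ for all }i,
\end{equation}
because then $Y\otimes e_a\otimes f_{a'}=0=Y\otimes e_{a'}\otimes f_a$. A \emph{Koszul localization} is a finite localization away from a set of objects $\one/a$. It is a filtered colimit of objects $f_a$.

We say that $Y'$ is \emph{built from $Y$ in $d$ steps} if it is a retract of an object with a filtration of length $d$ whose quotients are suspensions of $Y$.

\begin{lem}\label{uniform}
\begin{enumerate}
\item[(a)] Let $\alpha:X\to\one$ satisfy $\alpha\otimes Y=0$. If $Y'$ is built from $Y$ in $d$ steps, then $\alpha^{\otimes d}\otimes Y'=0$.
\item[(b)] Let $e\to\one\to f$ be an idempotent triangle. Suppose there is a $d$ such that $\alpha^{\otimes d}\otimes Y=0$ for every map $\alpha:X\to\one$ that has compact source and factors through $e$. Then $e\otimes Y=0$.
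\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows by induction on $d$. For (b), write $e$ as a filtered colimit of compact objects $X_i$, so that $e^{\otimes d}=\colim X_i^{\otimes d}$. The map $e^{\otimes d}\otimes e\otimes Y\to e\otimes Y$ is an equivalence, and on homotopy groups it is a colimit of zero maps.
\end{proof}

\subsection{Stable categories of comodules}
For a graded commutative Hopf algebra $B$, the category $\Stable(B)$ consists of complexes of injective graded comodules up to homotopy \cite{HPS,Pal01}. We also need its ungraded version $\cD(\Gamma)$ for a group $\Gamma$ over $k$. This is the category of modules over the commutative algebra $C^*(\Gamma)$ of cochains, in complexes of super vector spaces. Forgetting a grading is a conservative stable morphism.

For a homomorphism $x$, restriction $x^*$ is extension of scalars on cochains, and its right adjoint $x_*$ is conservative. If $\Gamma'\subseteq\Gamma$ is normal, then $Y|_{\Gamma'}=0$ if and only if $Y\otimes k[\Gamma/\Gamma']=0$. If $\Gamma_2\to\Gamma_0$ is surjective, then
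\begin{equation}\label{base}
C^*(\Gamma_1\times_{\Gamma_0}\Gamma_2)\simeq C^*(\Gamma_1)\otimes_{C^*(\Gamma_0)}C^*(\Gamma_2).
\end{equation}
Indeed, both sides correspond to the bounded below complex of $\Gamma_1$-representations that computes the cohomology of the kernel of $\Gamma_2\to\Gamma_0$.

Let $R(\Gamma)\subseteq H^*(\Gamma,k)$ be the commutative graded ring of classes whose parity equals their cohomological degree mod $2$. For $p=2$ let $R(\Gamma)=H^*(\Gamma,k)$. Our tuples $a$ are taken from this ring or its localizations.

\subsection{The Steenrod algebra}
Put $P=\FF_p[\xi_1,\xi_2,\ldots]$, so that $A=P$ for $p=2$ and $A=P\otimes\Lambda[\tau_0,\tau_1,\ldots]$ for odd $p$. Let $G=\Spec A$ and $G^+=\Spec P$. Write $B\{F\}$ and $B\{\!\{F\}\!\}$ for the twisted polynomial and power series rings in which $Fc=c^pF$. Milnor's coproduct formula identifies $G$, after inversion, with the group of matrices
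\[\begin{pmatrix}1&\sum_{i\geq0}\tau_iF^i\\0&1+\sum_{i\geq1}\xi_iF^i\end{pmatrix}.\]

Let $P_r=\FF_p[\xi_1^{p^r},\xi_2^{p^r},\ldots]$. The equations $\xi_i^{p^r}=0$ define the Frobenius kernels $G_{(r)}$ and $G^+_{(r)}$. Thus $Y|_{G_{(r)}}=0$ if and only if $Y\otimes P_r=0$.

Fix $r\geq1$ and put $H=G_{(r)}$. Let $W$ be the additive group of column vectors
\[\chi=\binom{\sum_{i\geq0}\mu_iF^i}{\sum_{i\geq0}\lambda_iF^i},\qquad \mu_i\text{ odd},\quad\lambda_i\text{ even},\quad\lambda_i^{p^r}=0.\]
On $H$ we have $F^r\xi_i=0$, so $(0\ \chi F^r)g=(0\ \chi F^r)$ for $g\in H$. Therefore $\chi\mapsto1+(0\ \chi F^r)$ defines an extension
\begin{equation}\label{ext}
1\to W\to H\to Q\to1
\end{equation}
with $Q$ finite, and conjugation by $g$ acts on $W$ as $\chi\mapsto g\chi$. This action commutes with right multiplication by $F$ and by scalars.

We use the following case of Palmieri's nilpotence theorem, from \cite[Theorem 5.1.5]{Pal01} for $p=2$ and \cite[Theorem A]{Pal26} for odd $p$.

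\begin{thm}[Palmieri]\label{nilp}
A nonzero ring in $\Stable(P)$ has nonzero restriction to $D^+=\Spec P/(\xi_1^p,\xi_2^{p^2},\xi_3^{p^3},\ldots)$.
\end{thm}

\section{Finite-dimensional Hopf algebras}

Keep $r$ fixed. Let $K=\Spec(\FF_p[t]/(t^{p^r})\otimes\Lambda[\theta])$, where $t$ and $\theta$ are primitive and $\theta$ is odd. Call a group \emph{admissible} if it is a limit of finite infinitesimal groups of height at most $r$ in whose Lie superalgebras any two odd elements have zero bracket. All subquotients of $K\times H$ are admissible. For admissible $\Gamma$, let $V(\Gamma)$ be the affine scheme whose points over a commutative algebra $B$ are the homomorphisms $K_B\to\Gamma_B$.

If $\q$ is a homogeneous prime ideal generated by a tuple $a$, put $\kappa(\q)=(\one/a)_\q$. The next theorem gathers known results.

\begin{thm}\label{finite}
There are a ring map $\epsilon:R(K)\to\FF_p$ and a class $u\in R^1(K)$ with $\epsilon(u)=1$ such that the following hold for every finite admissible group $\Gamma$.
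\begin{enumerate}
\item[(a)] The algebra $R(\Gamma)$ is finitely generated, and $\pi_*X$ is a finitely generated module over it for compact $X$.
\item[(b)] The map $V(\Gamma)\to\Spec R(\Gamma)$ given by $x\mapsto\epsilon\circ x^*$ is a universal homeomorphism.
\item[(c)] The localizing subcategory generated by $Y\in\cD(\Gamma)$ is generated by those $\kappa(\q)$ for which $Y\otimes\kappa(\q)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) is proved in \cite{FS,Dru}. Part (b) is \cite[Theorem 5.2]{SFB} for $p=2$ and the first main theorem of \cite{DK} for odd $p$. The latter uses Hopf maps out of
\[k[u_0,\ldots,u_{r-1},v]/(u_0^p,\ldots,u_{r-2}^p,u_{r-1}^p+v^2),\]
with $v$ odd and primitive. Admissibility forces $v^2$ to map to zero, and the quotient by $v^2$ is the group algebra of $K$.

Part (c) is the stratification theorem of \cite{BIKP18} for $p=2$ and \cite[Theorem 1.1]{BIKP20} for odd $p$. These references treat every prime except the irrelevant ideal. There $\kappa(\q)$ may be replaced by $k[\Gamma]$, and $Y\otimes k[\Gamma]$ is a sum of suspensions of $k[\Gamma]$.
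\end{proof}

By passage to limits, (b) holds for all admissible groups. Let $\oo$ be the largest homogeneous ideal in $\ker\epsilon$, so that $R(K)/\oo=\FF_p[u]$. Put $\kappa=\kappa(\oo)=u^{-1}\one/\oo$. We also write $\kappa$ for the objects obtained from this one by extension of scalars or inflation.

A \emph{point} of $\Gamma$ is a homomorphism $x:K_L\to\Gamma_L$ over an extension field $L$. Let $\p_x\subseteq R(\Gamma)$ be the preimage of $\oo\otimes L$. It is the largest homogeneous ideal in $\ker(\epsilon\circ x^*)$. We say that $Y$ \emph{vanishes at $x$} if $x^*Y\otimes\kappa=0$. This condition is unaffected by enlarging $L$.

\begin{lem}\label{points}
If $\Gamma$ is finite, then $x_*\kappa$ and $\kappa(\p_x)$ generate the same localizing subcategory. In particular, $Y$ vanishes at $x$ if and only if $Y\otimes\kappa(\p_x)=0$.
\end{lem}

\begin{proof}
Homogeneous elements of $\p_x$ act nilpotently on $x_*\kappa\neq0$, and the other homogeneous elements act invertibly. Apply Theorem \ref{finite}(c) and the projection formula.
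\end{proof}

For any idempotent triangle, exactly one of $e$ and $f$ vanishes at a given point. Indeed, if $x^*e\otimes\kappa\neq0$, then this object generates $\kappa$ by Theorem \ref{finite}(c), and it is killed by $x^*f$.

\begin{lem}\label{dvr}
Let $O$ be a discrete valuation ring, let $x\in V(\Gamma)(O)$, and let $e\to\one\to f$ be an idempotent triangle in $\cD(\Gamma)$. If $e$ vanishes at the special fiber of $x$, then it vanishes at the generic fiber.
\end{lem}

\begin{proof}
Extend scalars to $C^*(K)\otimes O$ and localize at the ideal $\m$ generated by $\oo$ and a uniformizer. The hypothesis says that $e\otimes\kappa(\m)=0$, and it suffices to prove that $e=0$ in this local category.

Let $\alpha:X\to\one$ have compact source and factor through $e$, and suppose that $\alpha\neq0$. Let $a_1,\ldots,a_l$ generate $\m$. By the Krull intersection theorem we can successively choose $n_1,\ldots,n_l$ so that the image of $\alpha$ in $[X,\one/(a_1^{n_1},\ldots,a_l^{n_l})]$ is nonzero. But this image factors through $e/(a_1^{n_1},\ldots,a_l^{n_l})=0$. Hence $\alpha=0$, and Lemma \ref{uniform}(b) applies.
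\end{proof}

\begin{lem}\label{compact}
Let $\Gamma$ be finite and let $s\in R(\Gamma)$ be homogeneous. A module $Y$ over $s^{-1}C^*(\Gamma)$ with finitely generated homotopy is compact.
\end{lem}

\begin{proof}
As a $C^*(\Gamma\times\Gamma)$-module, $C^*(\Gamma)$ corresponds to the representation $k[\Gamma]$, whose composition factors are trivial. So $Y$ has a filtration of length $n=\dim k[\Gamma]$ whose quotients are suspensions of the free $s^{-1}C^*(\Gamma)$-module $C^*(\Gamma)\otimes_kY$.

By Theorem \ref{finite}(a) there are maps $Y=Y_0\to Y_1\to\cdots\to Y_n$ that are zero on homotopy and have finite free fibers. The filtration shows that their composite is null. Thus $Y$ is a retract of the fiber of this composite, which is compact.
\end{proof}

\section{Split extensions}

In this section $k$ is algebraically closed, $K$ acts on $W$ through a homomorphism $K_k\to H_k$, and $\Gamma=K\ltimes W$. We prove the following result.

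\begin{thm}\label{split}
Let $e\to\one\to f$ be an idempotent triangle in $\cD(\Gamma)$, and let $f'$ be a Koszul localization. If $e\otimes f'$ vanishes at every point of $\Gamma$, then $e\otimes f'\otimes\kappa=0$.
\end{thm}

We may invert $u$ throughout. For a quotient $N$ of $W$ by a $K$-stable subgroup, put
\[\cR(N)=u^{-1}C^*(K\ltimes N),\qquad R_N=(u^{-1}R(K\ltimes N))^0.\]
After multiplying by powers of $u$, we take all tuples in $R_N$. Let $Z(N)$ be the scheme of sections of $K\ltimes N\to K$, or equivalently of cocycles $K\to N$. An element $a\in R_N$ defines a function $a(x)=\epsilon(x^*a)$ on $Z(N)$. Taking fibers over the identity of $K$ in Theorem \ref{finite}(b), we obtain an isomorphism of perfect closures
\begin{equation}\label{perf}
(R_N/\oo)^\perf\cong\mathcal O(Z(N))^\perf.
\end{equation}
In particular, an element that vanishes on all field-valued sections acts nilpotently on $\kappa$.

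We now cut $W$ into a finite head and a tail that does not depend on the position of the cut. Let $W_n=W/WF^n$, and let $T_n\subseteq W$ be the finite subgroup defined by
\[\lambda_i^{p^{n-i}}=0\quad(i<n),\qquad\lambda_i=\mu_i=0\quad(i\geq n).\]
The identity $F^j\lambda_iF^i=\lambda_i^{p^j}F^{i+j}$ shows that $T_n$ is $H$-stable. For $n\geq r$, the quotient $W/T_n$ has coordinates $\lambda_i^{p^{n-i}}$ for $n-r<i<n$, and $\lambda_i,\mu_i$ for $i\geq n$. Hence right multiplication by $F$ is an equivariant isomorphism $W/T_n\cong W/T_{n+1}$. Put
\[\overline W=W/T_r,\qquad\Delta=W/(T_r+WF^r),\]
and let $\rho_n$ be the map $W\to W/T_n\cong\overline W$. Since $T_n\cap WF^n=0$, for every $n\geq r$ we have
\begin{equation}\label{cut}
W\cong W_n\times_\Delta\overline W,\qquad\cR(W)\simeq\cR(W_n)\otimes_{\cR(\Delta)}\cR(\overline W).
\end{equation}
The second equivalence is \eqref{base}. The map $\overline W\to\Delta$ is independent of $n$.

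\begin{lem}\label{linear}
There are finitely many variables $z$ and countably many variables $w$ with $\mathcal O(Z(\overline W))^\perf\cong k[z,w]^\perf$, such that the image of $\mathcal O(Z(\Delta))^\perf$ is $k[z]^\perf$. The tautological cocycle is defined over $k[z,w]$, and its image in $\Delta$ is defined over $k[z]$.
\end{lem}

\begin{proof}
Under right multiplication by scalars, each coordinate of $\overline W$ has weight $p^i$ for some $i\geq0$. A map $K\to\overline W$ is described by the coefficients of these coordinates in the monomial basis of $k[K]$. The nilpotence conditions on the coordinates and the cocycle condition are additive equations in these coefficients. They are homogeneous for the weights, because $K$ commutes with right multiplication.

Write each coefficient of weight $p^i$ as the $p^i$th power of a new variable. Each equation then becomes a $p$-power of a linear form. So $\mathcal O(Z(\overline W))^\perf$ is the perfect closure of the symmetric algebra on the vector space presented by these variables and linear forms. Let $z$ be a basis for the span of the variables belonging to the coordinates of $\Delta$, and extend it to a basis by $w$. Every coefficient of the tautological cocycle is a power of a linear form, which gives the last assertion.
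\end{proof}

Let $L=k(w)$, and let a subscript $L$ denote extension of scalars. The tautological cocycle gives a map $\cR(\overline W)_L\to\cR(0)\otimes_kL[z]$. Through this map,
\[C=\kappa\otimes_kL[z]\]
is a module over $\cR(\overline W)_L$, and hence over $\cR(\Delta)_L$. Put $C'=\cR(\overline W)_L\otimes_{\cR(\Delta)_L}C$.

\begin{lem}\label{steps}
The module $C$ is compact over $\cR(\Delta)_L$. There is a $d$ such that the $\cR(\overline W)_L$-module $\kappa$ is built from $C'$ in $d$ steps.
\end{lem}

\begin{proof}
By \eqref{perf} and Lemma \ref{linear}, the map $R_\Delta\to k[z]$ is finite. Let $I$ be its kernel. A power of $\oo$ kills $\pi_*C$, so $\pi_*C$ is finitely generated over $(R_\Delta\otimes L)[u^{\pm1}]$, with support $V(I)$. Thus $C$ is compact by Lemma \ref{compact}.

By Nakayama's lemma and Theorem \ref{finite}(c), the objects $C$ and $\one/I$ generate the same localizing subcategory. Both are compact, so they generate the same thick subcategory. Now extend scalars to $\cR(\overline W)_L$. The generators of $I$ vanish on $Z(\overline W)^\perf$, so they act nilpotently on $\kappa$. Hence $\kappa$ lies in the thick subcategory generated by $\kappa/I$, and therefore in the one generated by $C'$.
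\end{proof}

We will need to pass from generic values of $w$ to special ones. The next lemma does this using the Frobenius invariance of local cohomology, as in Lyubeznik's theory of $F$-modules \cite{Lyu}.

\begin{lem}\label{special}
Let $\beta:X\to Y$ be a map of compact $\cR(W)$-modules, and let $a$ be a tuple in $R_W[t_1,\ldots,t_m]$. If $\beta\otimes f_a=0$ over $\cR(W)\otimes k(t)$, then $\beta\otimes f_{a(\omega)}=0$ for every $\omega\in(R_W)^m$.
\end{lem}

\begin{proof}
The class of $\beta$ in $\mathcal H=[X,Y[t]\otimes f_a]$ is killed by a nonzero polynomial $\phi\in k[t]$. Let $q>\deg\phi$ be a power of $p$. Since $f_a=f_{a^q}$ is defined over $\cR(W)[t^q]$, we have $\mathcal H=\mathcal H'\otimes_{k[t^q]}k[t]$ with $\beta\in\mathcal H'\otimes1$. The monomials of $\phi$ belong to a basis of $k[t]$ over $k[t^q]$. It follows that $\beta=0$ in $\mathcal H$.

Now tensor with $M=\cR(W)[t]/(t-\omega)$. By \eqref{swap} we have $M\otimes f_a\simeq M\otimes f_{a(\omega)}$. Since $\cR(W)\to M$ is an equivalence of $\cR(W)$-modules, the map $X\to Y\otimes f_{a(\omega)}$ is null.
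\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Let $\alpha:X\to\one$ be a map of compact $\cR(W)$-modules that factors through $e$. By Lemma \ref{uniform}(b), it suffices to prove that $\alpha^{\otimes d}\otimes\kappa\otimes f'=0$, with $d$ as in Lemma \ref{steps}.

Since $\cR(W)=\colim\cR(W_n)$, the map $\alpha$ is extended from a map $\alpha_n$ of compact $\cR(W_n)$-modules for some $n\geq r$. Using \eqref{cut}, put
\[M=\cR(W)_L\otimes_{\cR(\overline W)_L}C\simeq\cR(W_n)_L\otimes_{\cR(\Delta)_L}C.\]
This is an $\cR(W)_L$-module that is compact over $\cR(W_n)_L$. Call a section $x$ of $\Gamma$ over a perfect extension of $L$ \emph{generic} if $w_i(\rho_nx)=w_i$ for all $i$. We claim:
\begin{equation}\label{generic}
\text{if $Y$ vanishes at every generic section, then $Y\otimes M=0$.}
\end{equation}
Indeed, $Y\otimes M$ is a complex over the Noetherian ring $L[z]$, so it suffices to consider its derived fiber along a map from $L[z]$ to an algebraically closed field. By \eqref{base}, this fiber is $Y|_{\Gamma'}\otimes\kappa$, where $\Gamma'=\Gamma\times_{K\ltimes\overline W}K$ is formed using the specialized tautological section. The group $\Gamma'$ is finite, being an extension of $K$ by $T_n$. Only primes over $\oo$ can lie in the support of $Y|_{\Gamma'}\otimes\kappa$. By Theorem \ref{finite}(b) these come from sections of $\Gamma'$, which are generic. So \eqref{generic} follows from Lemma \ref{points} and Theorem \ref{finite}(c).

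In particular $e\otimes f'\otimes M=0$, so the map $X\otimes M\to M\otimes f'$ is null. Its source is compact over $\cR(W_n)_L$. Therefore
\begin{equation}\label{null}
X\otimes M\longrightarrow M\otimes f_a
\end{equation}
is null as a map of $\cR(W_n)_L$-modules, for one of the terms $f_a$ in the colimit defining $f'$.

By \eqref{cut} and Lemma \ref{linear}, the perfect ring $\mathcal O(Z(W))^\perf$ is generated by the functions on $Z(W_n)$ and the functions $w_i\circ\rho_n$. Apply \eqref{perf} and replace the $a_j$ by suitable powers. We obtain a power $q$ of $p$, elements $\omega_1,\ldots,\omega_m\in R_W$, and polynomials $\tilde a_j\in R_{W_n}[t_1,\ldots,t_m]$ such that
\[\omega_i(x)=w_i(\rho_nx)^q,\qquad a_j(x)=\tilde a_j(\omega)(x)\]
for every section $x$ over a perfect field.

The element $a_j-\tilde a_j(w^q)$ of $R_W\otimes L$ vanishes at every generic section. By \eqref{generic}, inverting it kills $M$. So by \eqref{swap} we may replace $f_a$ with $f_{\tilde a(w^q)}$ in \eqref{null}. This gives
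\[\alpha_n\otimes M\otimes f_{\tilde a(w^q)}=0,\]
where now all three factors are defined over $\cR(W_n)_L$.

Extension of scalars from $\cR(W_n)_L$ to $\cR(W)_L$ takes $M$ to $\rho_n^*C'$. By Lemmas \ref{steps} and \ref{uniform}(a), we conclude that
\[\alpha^{\otimes d}\otimes\kappa\otimes f_{\tilde a(w^q)}=0\]
over $L$, and hence over the subfield $k(w_1^q,\ldots,w_m^q)$. Lemma \ref{special} now gives $\alpha^{\otimes d}\otimes\kappa\otimes f_{\tilde a(\omega)}=0$. Finally, $a_j-\tilde a_j(\omega)$ acts nilpotently on $\kappa$, so \eqref{swap} yields $\alpha^{\otimes d}\otimes\kappa\otimes f_a=0$. Tensoring with $f'$ finishes the proof.
\end{proof}

\section{The Frobenius kernels}

Fix an idempotent triangle $e\to\one\to f$ in $\cD(H)$, where $H=G_{(r)}$. Identify the spaces $V(H)$ and $\Spec R(H)$, and let $\sigma(f)$ be the set of points at which $f$ does not vanish. We first show that the complement of $\sigma(f)$ is a union of supports of Koszul objects.

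\begin{lem}\label{constr}
The object $f$ vanishes at $x$ if and only if $s^{-1}f/a=0$ for some tuple $a$ in $\p_x$ and some homogeneous $s\notin\p_x$. Hence $\sigma(f)$ is closed in the constructible topology, and whether it contains $x$ depends only on $\p_x$.
\end{lem}

\begin{proof}
The condition is clearly sufficient. Suppose that $f$ vanishes at $x$. Let $\Lambda=u^{-1}\End(\one/\oo)$, formed in $\cD(K_L)$ over the field of definition of $x$. Write $H$ as the limit of finite quotients $H_n$. The rings $f\otimes_{C^*(H_n)}\Lambda$ have colimit $f\otimes_{C^*(H)}\Lambda=0$, so one of them is zero.

Let $\q\subseteq R(H_n)$ be the preimage of $\p_x$, with generating tuple $a$. By Lemma \ref{points}, $f$ kills the inflation of $\kappa(\q)$. So the ring $(f\otimes\End(\one/a))_\q$ is zero, and the unit of $f\otimes\End(\one/a)$ is killed by some $s\notin\q$.
\end{proof}

\begin{prop}\label{gener}
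The set $\sigma(f)$ is closed under generization.
\end{prop}

\begin{proof}
We begin with a map $T=\Spec O_0[z_1,z_2,\ldots]\to V(H)$, where $O_0$ is Noetherian, and show that the preimage $\sigma_T$ of $\sigma(f)$ is closed under generization. Let $y'$ specialize to $y\in\sigma_T$. For each $n$, choose a map from $O_0[z_1,\ldots,z_n]$ to a discrete valuation ring that realizes the specialization between the images of $y'$ and $y$. Enlarge this ring so that its residue field contains that of $y$, and lift the values at $y$ of the remaining $z_i$ arbitrarily. By Lemma \ref{dvr}, we get a point of $\sigma_T$ with the same image as $y'$ in $\Spec O_0[z_1,\ldots,z_n]$. These points converge to $y'$ in the constructible topology, so $y'\in\sigma_T$.

Now suppose the proposition is false. Then there are a perfect valuation ring $(O,\m)$ and a $\phi\in V(H)(O)$ whose closed point lies in $\sigma(f)$ and whose generic point does not. By Lemma \ref{constr}, there is a smallest prime of $O$ mapping into $\sigma(f)$. After localizing there, we may assume that only $\m$ does so.

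Regard $\phi$ as a matrix over $O[K]$ and write $\phi=\phi_0+(0\ \chi F^r)$, where $\phi_0$ has degree less than $r$ in $F$. The equation $\phi(gg')=\phi(g)\phi(g')$ becomes
\[\chi(gg')-\chi(g)-\phi_0(g)\chi(g')=\beta(g,g'),\]
where $(0\ \beta F^r)=\phi_0(g)\phi_0(g')-\phi_0(gg')$. Expand $\chi$ in the nonconstant monomials of $\FF_p[K]$, with coefficients in $O\{\!\{F\}\!\}$ written on the right, and compare coefficients. The equation takes the form
\[M\mathbf y=\beta,\]
where the matrix $M$ and the vector $\beta$ have entries in $O_1\{F\}$, and $O_1\subseteq O$ is generated by the finitely many coefficients of $\phi_0$. Conversely, a solution over any $O_1$-algebra gives a point of $V(H)$ over that algebra.

Choose $0\neq\varpi\in\m$ with $\m\cap O_1\subseteq\varpi O$. There are two cases.
\begin{itemize}
\item If $\sqrt{\varpi O}=\m$, then $O/\bigcap_n\varpi^nO$ has rank one. Replace $O$ by a perfect, maximally complete extension of this quotient with value group $\mathbb R$.
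\item Otherwise replace $O$ by $O/\sqrt{\varpi O}$. Every nonzero element in the image of $O_1$ is then a unit, so this image lies in a perfect subfield of $O$.
\end{itemize}
In both cases the closed point still lies in $\sigma(f)$ and the generic point does not. By Proposition \ref{equations}, the map $\Spec O\to V(H)$ factors through a scheme $T$ as in the first paragraph. This is a contradiction.
\end{proof}

\begin{lem}\label{koszul}
Every $x\notin\sigma(f)$ lies in $V(a)$ for some homogeneous tuple $a$ with $V(a)\cap\sigma(f)=\emptyset$. For every such tuple, $f/a=0$.
\end{lem}

\begin{proof}
By Lemma \ref{constr} and Proposition \ref{gener}, the set $V(\p_x)$ misses $\sigma(f)$. Compactness of the constructible topology gives a tuple $a$ in $\p_x$ with the same property.

For any such $a$, compactness also gives a finite cover of $V(a)$ by sets $V(a^{(i)})\smallsetminus V(s_i)$ with $s_i^{-1}f/a^{(i)}=0$. Suppose that $f/a\neq0$. If $Y\neq0$, then for any $c$ one of $Y/c$ and $c^{-1}Y$ is nonzero. So we can partition the set of all the $a^{(i)}_j$ and $s_i$ into subsets $c'$ and $c''$ with $(c'')^{-1}f/(a,c')\neq0$. Some prime then contains $a$ and $c'$ and misses $c''$. It lies in a member of the cover, so $a^{(i)}\subseteq c'$ and $s_i\in c''$ for some $i$. This contradicts $s_i^{-1}f/a^{(i)}=0$.
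\end{proof}

\begin{thm}\label{kernel}
Every smashing localization $f$ of $\cD(H)$ is the finite localization away from the objects $\one/a$ with $V(a)\cap\sigma(f)=\emptyset$. In particular, it is determined by $\sigma(f)$.
\end{thm}

\begin{proof}
Let $e'\to\one\to f'$ be this Koszul localization. By Lemma \ref{koszul}, we have $e'\otimes f=0$ and $\sigma(f')=\sigma(f)$. So $Y=e\otimes f'$ vanishes at every point, and we must show that $Y=0$.

By Theorem \ref{finite}(c) for the finite group $Q$ of \eqref{ext}, it suffices to show that $Y\otimes_{C^*(Q)}\kappa(\q)=0$ for each homogeneous prime $\q\subseteq R(Q)$. If no prime of $R(H)$ lies over $\q$, then some homogeneous $s\notin\q$ maps into $\q R(H)$, and $\kappa(\q)$ inflates to zero.

Otherwise there is a point $x$ of $H$, over an algebraically closed field, whose image $\bar x$ in $Q$ satisfies $\p_{\bar x}=\q$. By Lemma \ref{points} we may replace $\kappa(\q)$ by $\bar x_*\kappa$. By \eqref{base}, we must then show that $Y|_\Gamma\otimes\kappa=0$ for $\Gamma=K\times_QH$. The point $x$ splits the projection $\Gamma\to K$, so $\Gamma\cong K\ltimes W$ and Theorem \ref{split} applies.
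\end{proof}

\section{The dual Steenrod algebra $A$}

Two tasks remain. We must show that a Frobenius kernel detects the local objects of a given localization, and we must construct enough compact objects of $\Stable(A)$.

\begin{defn}
A self-map $v$ of a compact object $X$ in $\Stable(A)$ or $\Stable(P)$ is a \emph{test map} if there is an $r$ such that $Y\otimes P_r=0$ implies $Y\otimes v^{-1}X=0$ for every $Y$.
\end{defn}

Test maps are preserved by inflation $\Stable(P)\to\Stable(A)$, and by pullback along the Frobenius $\mathrm{Fr}:G^+\to G^+$, which sends $P_r$ to $P_{r+1}$. To see this, apply the right adjoint and the projection formula to all suspensions of $Y$.

The next lemma uses the Steinberg module, in the spirit of Mitchell \cite{Mit}, and a vanishing line argument like those in \cite{HS,Pal01}. Write $\alpha_p=\Spec\FF_p[y]/(y^p)$, and let $b\in H^2(\alpha_p)$ be the class of $((y+y')^p-y^p-y'^p)/p$.

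\begin{lem}\label{test}
Fix $t\geq1$ and let $U\subseteq G^+$ be defined by $\xi_1=\cdots=\xi_{t-1}=\xi_t^p=0$. Inflate $b$ along $\xi_t:U\to\alpha_p$. There is a test map $v$ on an object $X\in\Stable(P)$ such that $X|_U$ is a nonzero sum of suspensions of $\one$ and $v|_U$ is multiplication by a positive power of $b$.
\end{lem}

\begin{proof}
Rescale the internal grading so that $|\xi_j|=p^j-1$. Put $\delta=p(p^t-1)/2$. The \emph{weight} of a class is its internal degree minus $\delta$ times its total cohomological degree, so $b$ has weight zero.

\emph{Step 1: the object $X$.} The groups $U$ and $E=U\cap G^+_{(t+1)}$ are normal in $G^+$. The quotient $\Phi=G^+_{(t+1)}/E$ is a finite subgroup of the algebraic group $G^+/U$. Embed $(G^+/U)\rtimes\GG_m$ in some $GL_n$, and let $X$ be the restriction of the $(t+1)$st Steinberg module. This module is injective over the $(t+1)$st Frobenius kernel of $GL_n$ \cite[II.10.2]{Jan}, and hence over $\Phi$. So for every representation $M$ of $G^+/E$,
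\begin{equation}\label{steinberg}
H^i(G^+/E,X\otimes M)\cong H^i(G^+/G^+_{(t+1)},(X\otimes M)^\Phi).
\end{equation}
The augmentation ideal of $P_{t+1}$ vanishes below degree $p^{t+1}$. If $M$ is bigraded with weights at least $m$, the cobar complex therefore shows that \eqref{steinberg} has weights at least
\begin{equation}\label{line}
m+i(p^{t+1}-\delta)-c,
\end{equation}
where $c$ depends only on $X$. Note that $p^{t+1}>\delta$. The same estimate holds with $G^+/U$ in place of $G^+/E$.

\emph{Step 2: the map $v$.} The group $\Spec\FF_p[\xi_1,\ldots,\xi_t]$ is a central extension of $G^+/U$ by $\alpha_p$. Its Hochschild--Serre spectral sequence with coefficients in $\End(X)$ has
\[E_2=H^*(G^+/U,\End(X))\otimes H^*(\alpha_p).\]
By \eqref{line}, the differentials $d_i$ vanish on classes of weight zero for all large $i$. Since $b$ is central, the Leibniz rule shows that some $b^{p^j}$ is a permanent cycle. Let $v$ be the inflation of a class that it detects. Then $v|_U=b^{p^j}$.

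\emph{Step 3: the cohomology of $E$.} By the May spectral sequence, $H^*(E)$ is additively a subquotient of $\bigotimes\Lambda[h_{j,s}]\otimes\FF_p[b_{j,s}]$. Here $(j,s)$ runs over the pairs with $\xi_j^{p^s}\neq0$ on $E$, and $b_{t,0}=b$. The only generators of nonpositive weight are $b$ and $h_{t,0}$. The product of $h_{t,0}$ with any other $h_{j,s}$ has weight at least $p^t+p-2>0$. So the weights of $H^*(E)$ are bounded below, and the part of $H^{\mathrm{even}}(E)$ of nonpositive weight is spanned by the powers of $b$.

The subgroup $U_1=U\cap G^+_{(1)}$ is a product of copies of $\alpha_p$ with coordinates $\xi_j$ for $j\geq t$. Let $b_j\in H^2(U_1)$ be the corresponding classes. We claim that each $b_j$ extends to $E$. This is clear for $j=t$. For $j>t$, put $\eta=\xi_t$, $\nu=\xi_{j-t}^{p^t}$, and $\zeta=\xi_j$. On $E$ the functions $\eta$ and $\nu$ are additive, $\eta^p=\nu^p=0$, and the group law on $\zeta$ is $\zeta+\zeta'+\eta\nu'$. On the integral Heisenberg group with this law, consider the cochain
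\[\tfrac1p\big((\zeta+\zeta'+\eta\nu')^p-\zeta^p-\zeta'^p-\eta^p\nu'^p\big).\]
Up to sign, its coboundary is $\frac1pd(\eta^p)\smile\nu^p-\eta^p\smile\frac1pd(\nu^p)$. It therefore defines a cocycle on $E$, and this cocycle restricts to $b_j$.

Let $B\subseteq H^{\mathrm{even}}(E)$ be the preimage of $\FF_p[b_t,b_{t+1},\ldots]$ under restriction to $H^*(U_1)$ modulo nilpotents, and let $J\subseteq B$ be the kernel. Both are $G^+$-stable, $J$ has weights at least $1$, and $B/J=\FF_p[b_t,b_{t+1},\ldots]$.

If $1+y\in U_1$, then $Fy=0$, so $g(1+y)g^{-1}=1+yg^{-1}$ for $g\in G^+$. The $b_j$ transform as the Frobenius twists of the coordinates of $y$. It follows that $\xi_i^{p^{t+1}}\mapsto b_{t+i}/b_t$ defines an equivariant algebra map $P_{t+1}\to b^{-1}B/J$. Thus, if $M'$ is a $G^+/E$-equivariant module over $b^{-1}B/J$, then $(X\otimes M')^\Phi$ is a Hopf module over $P_{t+1}$ and is therefore cofree. By \eqref{steinberg},
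\begin{equation}\label{acyclic}
H^i(G^+/E,X\otimes M')=0\quad\text{for }i>0.
\end{equation}

\emph{Step 4: detection.} Let $Y$ be compact and put $M=H^*(E,Y)$. The weights of $M$ are bounded below. Consider the spectral sequence
\[E_2^{i,*}=H^i(G^+/E,X\otimes M)\Longrightarrow\pi_*(X\otimes Y),\]
on which $v$ acts as a power of $b$. Fix a weight. By \eqref{line}, only finitely many columns are nonzero in this weight. By the same estimate, $E_2^{i,*}$ injects in this weight into $H^i(G^+/E,X\otimes M/J^nM)$ for large $n$. For $i>0$ the latter group is $b$-power torsion, by \eqref{acyclic} applied to the modules $b^{-1}(J^lM/J^{l+1}M)$.

Hence every class in $\pi_*(X\otimes Y)$ that restricts to zero on $E$ is killed by a power of $v$. This statement passes to filtered colimits, so it holds for all $Y$. If $Y\otimes P_{t+1}=0$, then $Y|_E=0$, and so $Y\otimes v^{-1}X=0$.
\end{proof}

\begin{lem}\label{enough}
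Let $\Lambda\in\Stable(A)$ be a nonzero ring with $\Lambda\otimes A=0$. There are an object $B$ and a test map $v$ on some $X$ such that $\Lambda\otimes B\otimes X\neq0$ and $\Lambda\otimes B\otimes X/v=0$.
\end{lem}

\begin{proof}
First suppose that $\Lambda\otimes P=0$, as is automatic for $p=2$. The right adjoint to inflation is conservative and satisfies the projection formula, so we may assume that $\Lambda\in\Stable(P)$.

For $-1\leq s<t$, let $D(t,s)\subseteq D^+$ be defined by $\xi_1=\cdots=\xi_{t-1}=\xi_t^{p^{s+1}}=0$. These normal subgroups of $G^+$ form a descending chain, with $D(1,0)=D^+$ and $D(t,-1)=D(t+1,t)$. The rings $\Lambda\otimes\FF_p[G^+/D(t,s)]$ have colimit $\Lambda\otimes P=0$, and the first of them is nonzero by Theorem \ref{nilp}. So for some $0\leq s<t$, the ring $\Lambda$ is nonzero on $D(t,s)$ and zero on $D(t,s-1)$.

The quotient of these groups is $\alpha_p$, and over $\alpha_p$ the object $\one/b$ is built from the regular representation. Hence $b$ acts invertibly on $\Lambda|_{D(t,s)}$. Since $\mathrm{Fr}^s$ maps $D(t,s)$ into $U$ compatibly with $b$, we may take $B=\FF_p[G^+/D(t,s)]$ and the pullback along $\mathrm{Fr}^s$ of the test map of Lemma \ref{test}.

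Now suppose that $\Lambda\otimes P\neq0$, so that $p$ is odd. We use a familiar change of rings; compare \cite{Mil}. The category $\Stable(A)$ consists of the modules in $\Stable(P)$ over the cochain algebra of $\ker(G\to G^+)$. Grade this algebra by the number of $\tau$'s. Its $n$th piece has cohomology only in degree $n$, so as a commutative algebra it is equivalent to its cohomology $\FF_p[q_0,q_1,\ldots]$. The coaction is $q_n\mapsto\sum_i\xi_{n-i}^{p^i}\otimes q_i$.

Let $X_n$ be the quotient by $(q_0,\ldots,q_{n-1})$. It is a compact ring with a self-map $q_n$ whose cofiber is $X_{n+1}$. The assignment $\xi_j^{p^n}\mapsto q_{n+j}/q_n$ is a ring map $P_n\to q_n^{-1}X_n$, so $q_n$ is a test map. The rings $\Lambda\otimes P\otimes X_n$ have colimit $\Lambda\otimes A=0$. Take $B=P$ and the last $n$ for which this ring is nonzero.
\end{proof}

\begin{prop}\label{detect}
Let $f$ be a smashing localization of $\Stable(A)$ with $f\otimes A=0$. For all large $r$, every nonzero $f$-local object has nonzero restriction to $G_{(r)}$.
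\end{prop}

\begin{proof}
Let $\mathcal N_r$ be the class of $f$-local objects $Y$ with $Y\otimes P_r=0$. These classes decrease with $r$. Suppose none of them is zero. Call a ring $\Lambda$ \emph{large} if $\Lambda\otimes\mathcal N_r\neq0$ for every $r$, so that $f$ is large.

If $\Lambda$ is large and $v$ is a test map on $X$, then one of $\Lambda\otimes f_X$ and $\Lambda\otimes\End(X/v)$ is large. Otherwise, for large $r$ and all $Y\in\mathcal N_r$, the object $\Lambda\otimes Y$ would be killed by $f_X$, by $X/v$, and by $v^{-1}X$. It would then be killed by $f_X$ and $X$, and so it would be zero.

There are only countably many test maps up to equivalence. Starting with $f$, tensor successively with one of these two rings for each test map, keeping the result large. The colimit $\Lambda$ is a nonzero ring with $\Lambda\otimes A=0$. Choose $B$, $X$, and $v$ as in Lemma \ref{enough}. Since $\Lambda\otimes X\neq0$, the factor chosen for $v$ was $\End(X/v)$. But then $\Lambda\otimes B$ is a retract of $\Lambda\otimes B\otimes\End(X/v)=0$, a contradiction.
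\end{proof}

To construct compact objects we use the idempotents of J.~H.~Smith \cite[Appendix C]{Rav92}. For each $n\geq1$ there are an $N$ and an idempotent $\varepsilon\in\FF_p[\Sigma_N]$ such that, for an even vector space $V$, we have $\varepsilon V^{\otimes N}\neq0$ if and only if $\dim V\geq n$.

\begin{prop}\label{realize}
Let $f$ be a smashing localization of $\Stable(A)$, and let $x$ be a point of $H=G_{(r)}$ at which $f$ vanishes. There is a compact $X\in\Stable(A)$ that does not vanish at $x$ and satisfies $(f\otimes X)|_H=0$.
\end{prop}

\begin{proof}
We may assume that $f|_H\neq0$. The group $G^+\rtimes\GG_m$ acts on $H$ by conjugation and by the grading. Since $f$ comes from $\Stable(A)$, it vanishes at every translate of $x$. Let $x'$ be the translate by the generic point of this group. Then $\p_{x'}$ is the largest subrepresentation of $R(H)$ contained in $\p_x$.

By Lemma \ref{koszul}, there is a tuple $a$ in $\p_{x'}$ such that $V(a)$ misses $\sigma(f|_H)$. After taking powers, we may assume that its entries have a common even degree $m$. They generate a finite-dimensional subrepresentation $M\subseteq\p_x$. Replacing $M$ by its $p^j$th powers, we may also assume that $M$ acts as zero on $\kappa$ through $x$.

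Let $I$ be an injective resolution of the $A$-comodule $\FF_p$. Then $I^H$ is a complex of $A$-comodules with cohomology $H^*(H)$. Choose a finite-dimensional subcomodule $\widetilde M$ of its $m$-cocycles, even if $p$ is odd, that maps onto $M$. This gives a map $\gamma:\widetilde M\to\Sigma^m\one$ in $\Stable(A)$. Its restriction to $H$ is a tuple $c=(c_1,\ldots,c_n)$ spanning $M$, where $n=\dim\widetilde M$. Let $C$ be the fiber of $\gamma$, and put $X=\varepsilon C^{\otimes N}$.

After inverting any $c_i$, the object $C|_H$ becomes a sum of $n-1$ copies of the unit. Hence $c_i^{-1}X|_H=0$ for all $i$, and $X|_H$ lies in the localizing subcategory generated by $\one/c$. Since $V(c)$ misses $\sigma(f|_H)$, Lemma \ref{koszul} gives $(f\otimes X)|_H=0$.

On the other hand, $x^*\gamma\otimes\kappa=0$. So $x^*C\otimes\kappa\to\FF_p^n\otimes\kappa$ is a split epimorphism, and by induction so is $x^*C^{\otimes N}\otimes\kappa\to(\FF_p^n)^{\otimes N}\otimes\kappa$. The latter map is $\Sigma_N$-equivariant. Applying $\varepsilon$ to homotopy groups shows that $x^*X\otimes\kappa\neq0$.
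\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $e\to\one\to f$ be an idempotent triangle in $\Stable(A)$. Restriction to the trivial group takes values in graded vector spaces, so one of $e\otimes A$ and $f\otimes A$ is zero. If $e\otimes A=0$, then every bounded complex of injectives is $f$-local. The unit is the limit of the brutal truncations of an injective resolution, so it is $f$-local as well. In this case $f=\one$, which is finite.

Suppose that $f\otimes A=0$. Let $e'\to\one\to f'$ be the finite localization away from the compact objects killed by $f$. Then $e'\otimes f=0$, and we must show that $e\otimes f'=0$.

Let $H=G_{(r)}$, with $r$ large enough for Proposition \ref{detect} to apply to $f$. If $f$ vanishes at a point $x$ of $H$, then the object $X$ of Proposition \ref{realize} satisfies $f\otimes X=0$. Hence $f'\otimes X=0$. Since $X$ does not vanish at $x$, neither does $e'$, and so $f'$ does. The converse holds because $f=f\otimes f'$. Thus $\sigma(f'|_H)=\sigma(f|_H)$, and Theorem \ref{kernel} gives $f'|_H\simeq f|_H$.

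It follows that $f'\otimes A=0$, and that the $f'$-local object $e\otimes f'$ restricts to zero on $G_{(r)}$ for all large $r$. Proposition \ref{detect}, applied to $f'$, gives $e\otimes f'=0$.
\end{proof}

\begin{cor}
Every smashing localization of $\Stable(P)$ is finite.
\end{cor}

\begin{proof}
The Hopf algebra $P$ is a retract of $A$, and stable morphisms preserve finite localizations.
\end{proof}

We finish by showing that the theorem depends on the particular coproduct of $A$. The construction adapts Keller's example \cite{Kel}.

\begin{prop}\label{counter}
There is a connected commutative Hopf algebra $B$ of finite type over $\FF_2$ such that $\Stable(B)$ has a smashing localization that is not finite.
\end{prop}

\begin{proof}
Let $B$ be exterior on generators $x_n,y_n,z_n$ of degrees $n$, $n+2$, $2n+2$, for $n\geq1$. Let $x_n$ and $y_n$ be primitive, and let $z_n$ have reduced coproduct $x_{n+1}\otimes x_{n+1}+y_n\otimes x_n$. The corresponding classes in $\Ext^1_B$ satisfy $x_{n+1}^2=y_nx_n$.

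Let $\one'$ be the unit with all the $y_n$ inverted. The maps $x_n$ assemble to a map
\[e=\colim\big(\one'\xrightarrow{x_2/y_1}\one'\xrightarrow{x_3/y_2}\cdots\big)\longrightarrow\one'\]
with cofiber $f=\colim\one'/x_n$. Each $x_n$ is a multiple of $x_m^2$ for $m>n$, so it acts as zero on $\pi_*f$. Hence $e\otimes f=0$. Thus $f$ is a smashing localization of $\one'$-modules, and therefore of $\Stable(B)$.

Over $O=\FF_2[s^{1/2^\infty}]$, consider the Hopf map $B\to O[y]/(y^2)$ given by $x_n\mapsto s^{1/2^n}y$, $y_n\mapsto y$, and $z_n\mapsto0$. It induces a stable morphism to modules over $b^{-1}C^*(\alpha_2)\otimes O$. The image of $f$ has nonzero fiber at the origin of $\Spec O$ and zero generic fiber. No finite localization behaves in this way. Indeed, a compact module descends to some $\FF_2[s^{1/2^n}]$, so by Nakayama's lemma its generic fiber vanishes if its fiber at the origin does.
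\end{proof}

\appendix

\section{Frobenius-linear equations over valuation rings}

\begin{prop}\label{equations}
Let $O$ be a perfect valuation ring of characteristic $p$. Let $M$ be an $l\times m$ matrix and $\beta$ a column vector, both over $O\{F\}$. Assume that either
\begin{enumerate}
\item[(i)] $O$ is maximally complete with value group $\mathbb R$, or
\item[(ii)] the coefficients of $M$ lie in a perfect subfield of $O$.
\end{enumerate}
Let $\mathbf y\in O\{\!\{F\}\!\}^m$ satisfy $M\mathbf y=\beta$. Then, for every sufficiently large finitely generated subring $O_0\subseteq O$, there is a solution over $O_0[z_1,z_2,\ldots]$ that is carried to $\mathbf y$ by an $O_0$-algebra map to $O$.
\end{prop}

We use right $O$-modules. Since $O$ is perfect, we have $O\{\!\{F\}\!\}=\prod_iF^iO$. In these coordinates $M\mathbf y=\gamma$ is a system of $O$-linear equations, each in finitely many unknowns. Choose a bound for the degrees of $M$ and $\beta$, and let $\mathcal P\subseteq O\{F\}^l$ be the finite free module of vectors whose degree is at most this bound. Put
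\[\Sigma=\mathcal P\cap M\cdot O\{\!\{F\}\!\}^m.\]

\begin{lem}\label{states}
The $O$-module $\Sigma$ is finitely generated, and hence free.
\end{lem}

\begin{proof}
In case (ii) the linear system is defined over a field $k\subseteq O$. Applying $k$-linear functionals $O\to k$ to a solution shows that $\Sigma=\Sigma_k\otimes_kO$, where $\Sigma_k$ is the analogous finite-dimensional space over $k$.

In case (i) the ring $O$ is linearly compact, so a linear system is solvable if all its finite subsystems are. Hence $\Sigma=\bigcap_n\Sigma_n$, where $\Sigma_n$ consists of the $\gamma\in\mathcal P$ for which $M\mathbf y=\gamma$ is solvable modulo $F^n$. Each $\Sigma_n$ is finite free, because $O$ is a valuation ring.

The value group is dense, so $\gamma\m\subseteq\Sigma_n$ implies $\gamma\in\Sigma_n$ for any vector $\gamma$ over the fraction field. The same then holds for $\Sigma$. Therefore $\Sigma$ is the closed unit ball of the norm $\|\gamma\|=\inf\{|c|:\gamma\in\Sigma c\}$ on its span. A finite-dimensional normed space over a maximally complete field has an orthogonal basis. Since the value group is $\mathbb R$, this basis can be made orthonormal, and it is then a basis of $\Sigma$.
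\end{proof}

\begin{proof}[Proof of Proposition \ref{equations}]
Put
\[\Theta=\{(\gamma,y)\in\Sigma\oplus O^m:\gamma-My\in\Sigma F\}.\]
Since $O$ is perfect, $\Sigma F$ is a finitely generated right $O$-module. So $\Theta$ is finite free, by Lemma \ref{states} and the coherence of $O$. If $\gamma=M(y+\mathbf y'F)\in\Sigma$ with $y\in O^m$, then $\gamma-My=(M\mathbf y')F$ and $M\mathbf y'\in\Sigma$. Thus the projection $\Theta\to\Sigma$ is surjective.

Choose a basis of $\Sigma$, and let $S$ be the matrix with these columns. Choose a compatible basis of $\Theta$, so that an element of $\Theta$ has coordinates $(\sigma,z)$ with $\gamma=S\sigma$. There are then matrices $B$ and $C$ over $O$ with
\[(S\ \ 0)=MB+SCF,\]
where $y=B\binom\sigma z$. Write $\beta=S\sigma_0$, and let $O_0$ contain the coefficients of $M$, $S$, $B$, $C$, and $\sigma_0$.

For vectors $z_0,z_1,\ldots$ of indeterminates, define
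\[\sigma_{n+1}=C\binom{\sigma_n}{z_n}^{(p)},\qquad y_n=B\binom{\sigma_n}{z_n},\]
where $(p)$ denotes the entrywise $p$th power. Then $My_n=S\sigma_n-S\sigma_{n+1}F$. The sum telescopes, so $\sum_ny_nF^n$ is a solution over the polynomial ring on the entries of the $z_n$.

Finally, the given solution determines a sequence of elements of $\Theta$, obtained by removing its coefficients one at a time as in the first paragraph. Their coordinates $(\sigma_n,z_n)$ satisfy the same recursion, and this gives the required specialization.
\end{proof}

\end{document}
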